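\documentclass[11pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cE}{\mathcal E}
\newcommand{\dimH}{\dim_H}
\newcommand{\dimP}{\dim_P}

\begin{document}

\title{Exact approximation and irrationality exponents on analytic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which irrationality exponents $\mu_1,\mu_2,\dots$ can be taken simultaneously by the values of given real analytic functions of $k$ variables, and show that every non-empty joint level set has Hausdorff dimension $k-1+\inf 2/\mu_i$. If none of the functions is a rational function of another, all exponents occur, and the formula also holds for exact approximation sets with lower orders in $(2,\infty)$. This carries the product formula of Guo, Hussain, Li and Schleischitz (2026) over to analytic manifolds. It also gives the optimal form of Marques's solution of Mahler's problem: every non-rational analytic function sends some Liouville number to a number of exponent $2$. As a further application, a conjecture of Schleischitz on sums of numbers with exponents $\alpha\ge\beta$ is shown to hold precisely when $\alpha\le\beta(\beta+1)$. The main ingredient is an inequality of Roth's strength for the values of an analytic function at almost all fractions with a given denominator.
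\end{abstract}

\maketitle

\section{Exact approximation and analytic maps}

\subsection{Introduction and the main results}
For a non-increasing function $\psi:\N\to(0,\infty)$, let $W(\psi)$ be the set of $y\in\R$ for which $|y-p/q|<\psi(q)$ has infinitely many solutions $(p,q)\in\Z\times\N$. The exact approximation set and the lower order of $\psi$ are
\[
E(\psi)=W(\psi)\setminus\bigcup_{0<c<1}W(c\psi),\qquad
\lambda(\psi)=\liminf_{q\to\infty}\frac{-\log\psi(q)}{\log q}.
\]
A coarser measure of approximability is the irrationality exponent $\mu(y)$, the supremum of those $\nu$ for which $0<|y-p/q|<q^{-\nu}$ has infinitely many solutions. The sets
\[
M(\alpha)=\{y\in\R:\mu(y)=\alpha\},\qquad 2\le\alpha\le\infty,
\]
partition the irrationals, and $M(\infty)$ is the set of Liouville numbers. The Jarn\'ik--Besicovitch theorem \cite[Theorem~5.2]{BugBook} gives $\dimH\{y:\mu(y)\ge\alpha\}=2/\alpha$, where $2/\infty=0$. By work of Bugeaud \cite{Bug03} and of Bugeaud and Moreira \cite{BM}, one has $\dimH E(\psi)=2/\lambda(\psi)$ when $\psi(q)=o(q^{-2})$. See \cite{BdS,BGN} for other settings.

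Much less is known when several numbers are to be controlled at once. Following the work of Wang and Wu \cite{WW} on limsup sets, Guo, Hussain, Li and Schleischitz \cite{GHLS} proved that
\begin{equation}\label{eq:GHLS}
\dimH\bigl(E(\psi_1)\times\cdots\times E(\psi_k)\bigr)=k-1+\min_i\frac2{\lambda(\psi_i)}
\end{equation}
if $\psi_i(q)=o(q^{-2})$ and $\sum_q q\psi_i(q)<\infty$ for each $i$. In a product the coordinates can be moved one at a time. The older questions in the subject concern coordinates which depend on each other, that is, the intersection of such a product with a curve.

For the line $x+y=z$, Erd\H{o}s \cite{Erd} showed that $M(\infty)+M(\infty)=\R$. Schleischitz \cite{Sch} showed that $M(\alpha)+M(\beta)\supset M(2)$ when $\alpha,\beta>(5+\sqrt{17})/2$. For the graph of a non-constant $g\in\Q(X)$ there is an obstruction going back to Maillet \cite{Mai}: evaluating $g$ at the approximants of a transcendental number $y$ gives
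\begin{equation}\label{eq:Maillet}
\mu(g(y))\ge\frac{\mu(y)}{\deg g}.
\end{equation}
In particular $g$ preserves Liouville numbers, and Mahler \cite{Mah} asked in 1984 whether a transcendental entire function can do the same. Marques \cite{Mar1} recently answered this in the negative. He proved that every non-rational real analytic $f$ satisfies $\mu(f(x))\le100$ on some Cantor set of Liouville numbers $x$. In \cite{Mar2} he characterised the real rational functions which preserve Liouville numbers.

Behind these results lies one problem: \emph{which orders of approximation can the values of given analytic functions have at a common point, and how large is the set of such points?} We solve it completely for irrationality exponents, and for a wide class of exact approximation sets.

Throughout, $\Omega\subset\R^k$ is a non-empty connected open set and $(f_i)$ is a finite or countable family of non-constant real analytic functions on $\Omega$. A \emph{relation} is an identity
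\[
f_j=g(f_i),\qquad i\ne j,\quad g\in\R(X).
\]
This means that $g_2(f_i)f_j=g_1(f_i)$ on $\Omega$, where $g=g_1/g_2$ is in lowest terms with $g_2$ monic. Such a $g$ is non-constant and is determined by $(i,j)$, and no value of $f_i$ is a pole of $g$. We say that $g$ is of \emph{Roth type} if $\mu(g(x))=2$ for infinitely many $x\in\Q$. A rational function which takes rational values at infinitely many rational points lies in $\Q(X)$. Hence, by Roth's theorem \cite{Roth}, every $g\notin\Q(X)$ with real algebraic coefficients is of Roth type.

\begin{theorem}\label{thm:exact}
Let the functions $\psi_i$ be non-increasing, with $\lambda_i=\lambda(\psi_i)\in(2,\infty)$. Suppose that in every relation $f_j=g(f_i)$, if there are any, either $g$ is of Roth type, or $g\in\Q(X)$ and $\lambda_j>\lambda_i/\deg g$. Then
\[
\dimH\{x\in\Omega: f_i(x)\in E(\psi_i)\text{ for all }i\}=k-1+\inf_i\frac2{\lambda_i},
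\]
and this set has packing dimension $k$.
\end{theorem}

Taking the coordinate functions of $\R^k$ gives \eqref{eq:GHLS} for lower orders in $(2,\infty)$. However, the number of functions is now unrelated to the number of variables. For example, $x$, $e^x$, $\log x$ and $\sin x$ can be given four unrelated exact orders of approximation. For exponents the endpoints $2$ and $\infty$ are allowed, and we obtain a converse to Maillet's inequality.

\begin{theorem}\label{thm:exp}
Suppose that in every relation $f_j=g(f_i)$ the function $g$ is of Roth type or lies in $\Q(X)$. Let $\mu_i\in[2,\infty]$. The set
\begin{equation}\label{eq:level}
\{x\in\Omega:\mu(f_i(x))=\mu_i\text{ for all }i\}
\end{equation}
is non-empty if and only if $\mu_j\ge\mu_i/\deg g$ for every relation $f_j=g(f_i)$ with $g\in\Q(X)$. In that case it has Hausdorff dimension $k-1+\inf_i2/\mu_i$ and packing dimension $k$.
\end{theorem}

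Theorem~\ref{thm:full} below removes the hypothesis on the relations. We first record three consequences of these results.

\begin{corollary}\label{cor:Mahler}
Let $f$ be a non-rational real analytic function on an open interval $I$, and let $2\le\beta\le\alpha\le\infty$. Then
\[
\dimH\{x\in I:\mu(x)=\alpha,\ \mu(f(x))=\beta\}=\min\{2/\alpha,\,2/\beta\},
\]
and this set has packing dimension $1$. If $f$ is transcendental, the same holds for all $\alpha,\beta\in[2,\infty]$.
\end{corollary}

The case $(\alpha,\beta)=(\infty,2)$ replaces the bound $100$ of \cite{Mar1} by the least exponent that an irrational number can have. Moreover, every other exponent is also attained by $f$ at Liouville numbers.

\begin{corollary}\label{cor:powers}
A sequence $(\mu_n)_{n\ge1}$ in $[2,\infty]$ equals $(\mu(x^n))_{n\ge1}$ for some real $x$ if and only if $\mu_{dn}\ge\mu_n/d$ for all $d,n\in\N$.
\end{corollary}

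\begin{corollary}\label{cor:sums}
Let $A_1,A_2,A_3$ be three sets of the form $M(\alpha)$ with $2\le\alpha\le\infty$, or three sets of the form $E(\psi)$ with $2<\lambda(\psi)<\infty$. Then
\[
A_1+A_2\supset M(2),\qquad A_1\cdot A_2\supset M(2),\qquad A_1+A_2+A_3=\R.
\]
\end{corollary}

The last two assertions answer two problems posed in \cite[Section~3.2]{Sch}. The arithmetic input for all of these results is a counting estimate, whose simplest form is as follows.

\begin{theorem}\label{thm:Roth}
Let $f$ be a non-rational real analytic function on an open interval containing the compact interval $J$. For all $\varepsilon>0$ and $L\ge1$ there is $\eta>0$ such that, for every large $q\in\N$, all but at most $q^{1-\eta}$ of the integers $p\in qJ$ satisfy
\[
\Bigl|f\Bigl(\frac pq\Bigr)-\frac rs\Bigr|>\frac{1}{q^{\varepsilon}s^2}\qquad\text{for all } r\in\Z,\ 1\le s\le q^L.
\]
\end{theorem}

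No arithmetic assumption is made on $f$. By Dirichlet's theorem, the exponent $2$ cannot be lowered.

\subsection{On the conditions}
A relation with arbitrary real coefficients can cause an obstruction by being close to rational functions over $\Q$. Write $R\in\Q(X)$ as $A/B$ with $A,B$ coprime in $\Z[X]$, and put
\[
h(R)=\max\{\|A\|,\|B\|\},\qquad \delta(g,R)=\frac{\|Bg_1-Ag_2\|}{h(R)},
\]
where $\|\cdot\|$ is the largest absolute value of a coefficient. We call a real number $Q>1$ \emph{$(\lambda,\sigma,D)$-resonant} for a non-constant $g\in\R(X)$ if some $R\in\Q(X)$ with $1\le\deg R\le D$ satisfies
\begin{equation}\label{eq:res}
\max\{\delta(g,R),\,Q^{-\lambda}\}\le\bigl(h(R)\,Q^{\deg R}\bigr)^{-\sigma}.
\end{equation}
If a denominator $q$ is resonant and $|y-p/q|<q^{-\lambda}$, then $R(p/q)$ approximates $g(y)$ to order $\sigma$. The next theorem says that this is the only obstruction there is.

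\begin{theorem}\label{thm:full}
Let $(f_i)$ be any finite or countable family of non-constant real analytic functions on $\Omega$, and let $\mu_i\in[2,\infty]$. The following are equivalent.
\begin{enumerate}[\rm(a)]
\item The set \eqref{eq:level} is non-empty.
\item The set \eqref{eq:level} has Hausdorff dimension $k-1+\inf_i2/\mu_i$ and packing dimension $k$.
\item For every $i$, every $0<\lambda<\mu_i$, every $D\in\N$, and every finite collection of relations $f_j=g^{(j)}(f_i)$ and real numbers $\sigma_j>\mu_j$, there are arbitrarily large $Q$ which are not $(\lambda,\sigma_j,D)$-resonant for $g^{(j)}$ for any $j$ in the collection.
\end{enumerate}
\end{theorem}

Resonances matter already for lines. Schleischitz \cite[Section~3.2]{Sch} conjectured that the complement of $M(\alpha)+M(\beta)$ has Hausdorff dimension zero for all $\alpha,\beta\in[2,\infty]$. The answer turns out to depend on a threshold.

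\begin{theorem}\label{thm:sum}
Let $2\le\beta\le\alpha\le\infty$.
\begin{enumerate}[\rm(i)]
\item If $\alpha\le\beta(\beta+1)$, then $M(\alpha)+M(\beta)$ contains every irrational number.
\item If $\alpha>\beta(\beta+1)$, then the complement of $M(\alpha)+M(\beta)$ has positive Hausdorff dimension.
\end{enumerate}
\end{theorem}

Since $\mu(z-x)=\mu(x)$ for rational $z$, the sumset in (i) is $\R$ if $\alpha=\beta$, and $\R\setminus\Q$ otherwise.

\begin{remark}
Analyticity cannot be weakened to smoothness, because there are transcendental $C^\infty$ diffeomorphisms which preserve Liouville numbers \cite{Mar3}. Also, unlike \eqref{eq:GHLS}, Theorem~\ref{thm:exact} fails if $\lambda_i=\infty$ is allowed. Indeed, take a transcendental entire $f$ with $f(\Q)\subset\Q$. If $\psi_1$ decays fast enough, then $f$ maps $E(\psi_1)\cap(0,1)$ into $\Q\cup M(\infty)$; compare \cite{MM}. Our method does not treat exact approximation sets with $\lambda(\psi)=2$, and we leave that case open.
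\end{remark}

\subsection{Outline of the proof}
To make $f_i(x)$ well approximable, we confine it to a very short interval next to a fraction $p/q$. This confines $f_j(x)$ to a very short interval next to $g(p/q)$, where $g=f_j\circ f_i^{-1}$. We must therefore know that $g(p/q)$ usually has no good rational approximation, even with a denominator as large as a high power of $q$.

As in \cite{Mar1}, which builds on the method of Bombieri and Pila \cite{BP}, we capture the good approximations locally on the graph of a rational function. The new point is to fix $q$ and to work on very short blocks of consecutive numerators. The degree of the auxiliary function then costs almost nothing, and this is what gives the exponent $2$. A single block yields no contradiction. We therefore follow each auxiliary function along the maximal interval on which it remains a good approximation, and show that these intervals are essentially disjoint. This last step is a discrete version of the non-divergence argument of Kleinbock and Margulis \cite{KM}. Section~\ref{sec:nested} turns the count into a construction in one variable, and Section~\ref{sec:manifold} passes to $k$ variables.

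We use the following conventions.
\begin{itemize}
\item $|Y|$ is the Lebesgue measure of $Y\subset\R$, and $qJ=\{qx:x\in J\}$. The compact intervals $J$ and $U$ have positive length.
\item A \emph{coprime pair} is a pair $(A,B)\in\Z[X]^2$ with no common divisor in $\Z[X]$ other than $\pm1$. Its degree is $\max\{\deg A,\deg B\}$.
\item Implied constants may depend on the functions, intervals and exponents fixed in a statement, but not on $q$, $Q$, $S$ or $\Delta$.
\end{itemize}

\section{Auxiliary lemmas}

\subsection{Distribution of rationals near an analytic graph}
We begin with two elementary facts. The first is a form of the $(C,\alpha)$-good property of \cite{KM}, and we include a proof.

\begin{lem}\label{lem:good}
Let $\mathcal V$ be a finite-dimensional space of real analytic functions on an open interval containing $J$. There are $M\in\N$ and $C>0$ such that every non-zero $h\in\mathcal V$ has at most $M$ zeros in $J$ and has the following property. For every interval $T\subset J$ of positive length and every $0<\delta<1$, the set
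$\{x\in T:|h(x)|\le\delta\sup_T|h|\}$
is covered by $M$ intervals of length at most $C\delta^{1/M}|T|$.
\end{lem}

\begin{proof}
Extend $\mathcal V$ holomorphically to an open rectangle around $J$, and fix a norm on $\mathcal V$. Given $h_0$ of norm one, choose a smaller closed rectangle $\Pi$, with $J$ in its interior, such that $h_0$ has no zero on $\partial\Pi$. For $h$ close to $h_0$, let $P_h$ be the monic polynomial whose roots are the zeros of $h$ in $\Pi$, with multiplicity. Its degree is constant by Rouch\'e's theorem, and its roots stay away from $\partial\Pi$. Thus $|h/P_h|\asymp1$ on $\partial\Pi$, and hence on $\Pi$ by the maximum principle applied to $h/P_h$ and its reciprocal. By compactness, every $h$ of norm one satisfies $|h|\asymp|P_h|$ on $J$, with uniform constants, for some monic complex polynomial $P_h$ of degree at most $M$.

Let $0<\omega\le1$. If $x\in T$ is at distance at least $\omega|T|$ from all roots of $P_h$, then $|P_h(x')|\le(2/\omega)^M|P_h(x)|$ for all $x'\in T$. So $\sup_T|h|\le C_1\omega^{-M}|h(x)|$ with a uniform $C_1$. Now take $\omega=(2C_1\delta)^{1/M}$. If this exceeds $1$, then $T$ itself is an admissible cover.
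\end{proof}

\begin{lem}\label{lem:gcd}
Let $H\ge2$ and $D\ge1$, and let $(A,B)$ be a coprime pair of degree at most $D$ with $\|A\|,\|B\|\le H^C$. The number of integers $0\le u\le H$ with $\gcd(A(u),B(u))>H$ is $O_{C,D}(H^{1-1/(2D^2)})$.
\end{lem}

\begin{proof}
The ideal $(A,B)$ contains a non-zero integer of size $H^{O(1)}$. This is the resultant if both polynomials are non-constant, and one of the polynomials otherwise. By the divisor bound, $\gcd(A(u),B(u))$ takes $O(H^{1/(2D^2)})$ values.

Fix one such value $n>H$, and suppose that it is taken at $u_0<\dots<u_D$. By Cramer's rule, $n$ divides the product of the Vandermonde determinant of these points with any coefficient of $A$ or $B$. The coefficients are jointly coprime, so $n$ divides the determinant. Hence $(u_D-u_0)^{D^2}>H$. The value $n$ is therefore taken $O(H^{1-1/D^2})$ times in $[0,H]$.
\end{proof}

The next proposition is the heart of the paper. It says that good approximations to $f(p/q)$ are rare, unless a single pair of polynomials produces them for all $p$.

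\begin{prop}\label{prop:inverse}
Let $f$ be real analytic on an open interval containing $J$, and let $0<\varepsilon<1\le L$. There are $D\in\N$ and $\eta>0$ such that, for all large $q\in\N$ and all
\[
S\ge1,\qquad \Delta\ge q^{-L}\qquad\text{with}\qquad S\Delta\le q^{-\varepsilon},
\]
at least one of the following holds.
\begin{enumerate}[\rm(A)]
\item At most $q^{1-\eta}$ integers $p\in qJ$ admit integers $r,s$ with $1\le s\le S$ and $|sf(p/q)-r|\le\Delta$.
\item There is a coprime pair $(A,B)$ of degree at most $D$ such that
\[
|B(qx)|\le Sq^{\varepsilon/4},\qquad |B(qx)f(x)-A(qx)|\le\Delta q^{\varepsilon/4}\qquad\text{for all }x\in J.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Put $F(t)=f(t/q)$ and $\Lambda=(S\Delta)^{-1}$. Then $q^\varepsilon\le\Lambda\le q^L$ and $S\le q^L$. For $t\in qJ$ define a norm on $\R^2$ by
\[
N_t(a,b)=\max\Bigl\{\frac{|b|}S,\ \frac{|bF(t)-a|}\Delta\Bigr\}.
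\]
Any two vectors satisfy
\begin{equation}\label{eq:det}
|\det(v,v')|\le2\Lambda^{-1}N_t(v)N_t(v').
\end{equation}
Call $p$ \emph{bad} if it is counted in (A). For each bad $p$ there is a primitive vector $v_p\in\Z^2$ with $N_p(v_p)\le1$. Set
\[
\ell=\lceil4L\rceil,\qquad d=\lceil3L\ell/\varepsilon\rceil,\qquad D=d+\ell,\qquad H=q^{\varepsilon/(10D)}.
\]
Split the integers of $qJ$ into $O(q/H)$ blocks, each consisting of at most $H$ consecutive integers.

\smallskip
\emph{Step 1: an auxiliary pair for each block.} Consider a block with first element $p_0$, and let $P(u)$ be the Taylor polynomial of order $\ell$ of $F(p_0+u)$. Then $\|P\|\ll1$, and for $p_0+u$ in the block,
\begin{equation}\label{eq:Taylor}
|F(p_0+u)-P(u)|\ll(H/q)^{\ell+1}\le q^{-2L}\le\Delta/S.
\end{equation}
We look for $A_0,B_0\in\Z[X]$, not both zero, with $\deg A_0\le D$, $\deg B_0\le d$ and
\begin{equation}\label{eq:Mink}
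\|B_0\|\le S\Lambda^{2/3},\qquad\|B_0P-A_0\|\le\Delta\Lambda^{2/3}.
\end{equation}
The coefficients of $B_0$ and of $B_0P-A_0$ are $d+D+2$ linear forms in as many unknowns, with determinant $\pm1$. The product of the bounds is
\[
\Lambda^{(d+1)/3}(\Delta\Lambda^{2/3})^\ell>q^{\varepsilon d/3-L\ell}\ge1.
\]
So Minkowski's linear forms theorem gives a solution.

Divide $A_0,B_0$ by their greatest common divisor in $\Z[X]$ to get a coprime pair $(A_1,B_1)$. Real polynomials of bounded degree satisfy $\|P_1\|\|P_2\|\ll\|P_1P_2\|$, by compactness. Hence $(A_1,B_1)$ satisfies \eqref{eq:Mink} up to a constant factor. In particular its coefficients are $O(q^{2L})$, so they are at most $H^{O(1)}$.

Let $V(t)=(A_1(t-p_0),B_1(t-p_0))$, which is again a coprime pair. By \eqref{eq:Taylor}, every $p$ in the block satisfies
\[
N_p(V(p))\ll\Lambda^{2/3}H^D\le\Lambda^{2/3+1/10}.
\]
If $p$ is bad, \eqref{eq:det} shows that the integer $\det(V(p),v_p)$ vanishes. Thus $V(p)=\pm n_pv_p$, where $n_p$ is the greatest common divisor of the entries of $V(p)$. By Lemma~\ref{lem:gcd}, all but $O(H^{1-1/(2D^2)})$ of the bad $p$ in the block therefore satisfy the much stronger bound
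\begin{equation}\label{eq:small}
N_p(V(p))\le H.
\end{equation}

\smallskip
\emph{Step 2: maximal intervals.} For any coprime pair $V=(A,B)$ of degree at most $D$, let
\[
\mathcal O(V)=\{t\in qJ:N_t(V(t))<H^2\}.
\]
If $\mathcal O(V)=qJ$ for some $V$, then (B) holds. Assume from now on that this never happens.

We use Lemma~\ref{lem:good} for the span of the functions $x^n$ and $x^nf(x)$ with $0\le n\le D$. This space contains the constants and the two functions
\[
h_1(x)=B(qx)/S,\qquad h_2(x)=(B(qx)f(x)-A(qx))/\Delta .
\]
If one of $h_1\pm H^2$, $h_2\pm H^2$ vanishes identically, then $\mathcal O(V)$ is empty. Otherwise these four functions have $O(1)$ zeros in $J$. So $\mathcal O(V)$ has $O(1)$ components. Each component $T$ has an endpoint $t$ with $N_t(V(t))=H^2$. Hence one of $|h_1|,|h_2|$ has supremum $H^2$ on $q^{-1}T$, and the lemma gives
\begin{equation}\label{eq:inT}
\#\{p\in T\cap\Z:N_p(V(p))\le H\}\ll H^{-1/M}|T|+1.
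\end{equation}

Call a component \emph{long} if its length is at least $H^{1/2}$. Let $T$ and $T'$ be long components belonging to pairs $V=(A,B)$ and $V'=(A',B')\ne\pm V$. The polynomial $AB'-A'B$ is non-zero and has degree at most $2D$. By \eqref{eq:det} it vanishes at every integer of $T\cap T'$, because $2H^4<\Lambda$. Thus $|T\cap T'|\le2D+1$, and for large $q$ the middle thirds of $T$ and $T'$ are disjoint. Different components belonging to the same pair are disjoint as well. Summing over all pairs $V$ up to sign and all their long components, we get
\begin{equation}\label{eq:pack}
\sum|T|\le3q|J|.
\end{equation}

\smallskip
\emph{Step 3: the count.} A bad $p$ which satisfies \eqref{eq:small} for the pair $V$ of its block lies in a component of $\mathcal O(V)$. Components which are not long account for $O(H^{1/2})$ such integers per block. The long components are handled, for all blocks together, by \eqref{eq:inT} and \eqref{eq:pack}. The number of bad integers is therefore
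\[
\ll\frac qH\bigl(H^{1-1/(2D^2)}+H^{1/2}\bigr)+q\bigl(H^{-1/M}+H^{-1/2}\bigr).
\]
Since $H$ is a fixed positive power of $q$, this proves (A).
\end{proof}

If $f$ is not rational, then $\sup_J|Bf-A|$ is a norm on the space of pairs of real polynomials of degree at most $D$. In that case
\begin{equation}\label{eq:nonrat}
\sup_J|Bf-A|\gg1\qquad\text{for all non-zero }(A,B)\in\Z[X]^2\text{ of degree at most }D.
\end{equation}

\subsection{Selection criterion}
For a rational function, alternative (B) can occur. We show that, apart from a few prime denominators, it occurs only at resonant scales. By convention, no $Q$ is resonant for a non-rational function.

\begin{lem}[Counting lemma]\label{lem:count}
Let $g$ be non-constant and real analytic on an open interval containing $J$. Let $\lambda>0$, $\tau>\sigma>2$ and $C\ge1$. There are $D\in\N$ and $\eta>0$ with the following property. If $Q$ is large and is not $(\lambda,\sigma,D)$-resonant for $g$, then at most $Q^{2-\eta}$ pairs $(p,q)$, with $q\in[Q/2,Q]$ prime and $p\in qJ\cap\Z$, admit integers $r,s$ such that
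\begin{equation}\label{eq:badpair}
Q^{1/3}\le s\le Q^{\lambda/\tau},\qquad\Bigl|g\Bigl(\frac pq\Bigr)-\frac rs\Bigr|\le Cs^{-\tau}.
\end{equation}
\end{lem}

\begin{proof}
It suffices to treat the range $S/2<s\le S$ for each of the $O(\log Q)$ powers of two $S\in[Q^{1/3},2Q^{\lambda/\tau}]$. Put
\[
\Delta=C(S/2)^{1-\tau},\qquad\varepsilon=\min\Bigl\{\frac12,\frac{\tau-\sigma}{4\sigma}\Bigr\},\qquad L=\lambda+1.
\]
Since $\varepsilon<(\tau-2)/3$, for large $Q$ we have $S\Delta\le Q^{-\varepsilon}$ and $\Delta\ge Q^{-\lambda}\ge q^{-L}$. So Proposition~\ref{prop:inverse} applies to every $q\in[Q/2,Q]$, and we take $D$ from it. The primes satisfying (A) make an acceptable contribution. It remains to show that, for fixed $S$, only $O(1)$ primes satisfy (B).

Suppose that $q$ satisfies (B). Write $(A(qX),B(qX))=c\,(A_0,B_0)$ with $c\in\N$ and $(A_0,B_0)$ a coprime pair. On $J$ we have
\begin{equation}\label{eq:global}
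|B_0|\le SQ^{\varepsilon/4}/c,\qquad|B_0g-A_0|\le\Delta Q^{\varepsilon/4}/c .
\end{equation}
The second bound tends to zero as $Q\to\infty$. Hence $g$ is rational by \eqref{eq:nonrat}, and $B_0\ne0$. Also $R=A_0/B_0$ has degree $e\ge1$, because $g$ is not constant. Put $h=h(R)$. By \eqref{eq:global} and the equivalence of norms,
\begin{equation}\label{eq:hc}
hc\ll SQ^{\varepsilon/4},\qquad\delta(g,R)\ll\frac{S^{1-\tau}Q^{\varepsilon/4}}{hc}.
\end{equation}

If another prime gives the pair $(A_0',B_0')$, then $|A_0B_0'-A_0'B_0|\le2S\Delta Q^{\varepsilon/2}\le2Q^{-\varepsilon/2}$ on $J$. An integer polynomial of bounded degree which is this small on $J$ is zero. Thus $(A_0,B_0)$ is independent of $q$, up to sign. Fix a non-zero coefficient of $X^e$ in $A_0$ or $B_0$. It has size $Q^{O(1)}$, so it is divisible by only $O(1)$ primes in $[Q/2,Q]$.

Suppose that some other prime $q$ satisfies (B). The coefficients of $X^e$ in $A(qX)$ and $B(qX)$ are multiples of $q^e$, so $q^e\mid c$. Hence $T=hQ^e$ satisfies $T\ll hc$. From \eqref{eq:hc} and $Q^{-\lambda}\ll S^{-\tau}$ we obtain
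\[
T^\sigma\max\{\delta(g,R),Q^{-\lambda}\}\ll S^{\sigma-\tau}Q^{\varepsilon\sigma/4}\le Q^{-(\tau-\sigma)/3+(\tau-\sigma)/16}.
\]
For large $Q$ this gives \eqref{eq:res}, contrary to the assumption on $Q$.
\end{proof}

The next lemma supplies non-resonant scales in the cases that we need.

\begin{lem}\label{lem:nonres}
Let $g\in\R(X)$ be non-constant, and let $\lambda>0$, $\sigma>2$ and $D\in\N$.
\begin{enumerate}[\rm(i)]
\item If $g\in\Q(X)$ and $\sigma\deg g>\lambda$, then no large $Q$ is $(\lambda,\sigma,D)$-resonant for $g$.
\item The same conclusion holds if $g$ is of Roth type.
\item If $g=z-X$ with $z$ irrational and $\lambda<\sigma(\sigma+1)$, then there are arbitrarily large $Q$ which are not $(\lambda,\sigma,D)$-resonant for $g$.
\end{enumerate}
\end{lem}

\begin{proof}
If $R=A/B$ satisfies \eqref{eq:res} and $h=h(R)$, then
\begin{equation}\label{eq:res2}
\|Bg_1-Ag_2\|\le h^{1-\sigma}Q^{-\sigma},\qquad hQ^{\deg R}\le Q^{\lambda/\sigma}.
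\end{equation}

(i) The coefficients of $Bg_1-Ag_2$ are rationals with bounded denominators, so they vanish for large $Q$. Then $R=g$, and \eqref{eq:res2} gives $\deg g\le\lambda/\sigma$, a contradiction.

(ii) Fix $D+1$ rational numbers $x$ with $\mu(g(x))=2$. At one of them $B(x)\neq0$. Clearing denominators, we obtain integers $a,b$ with $0<|b|\ll h$ and $|bg(x)-a|\ll h^{1-\sigma}Q^{-\sigma}$. On the other hand $|bg(x)-a|\gg|b|^{1-\sigma}\gg h^{1-\sigma}$, since $\sigma>2$. So $Q$ is bounded.

(iii) Choose $\omega>0$ with $\lambda/\sigma-1<\omega<\sigma$, and let $Q=s_n^{1/\omega}$, where $s_n$ is the denominator of the $n$th convergent of $z$. Suppose that $Q$ is resonant, and let $b$ be a non-zero coefficient of $B$. By \eqref{eq:res2}, $bz$ is within $Q^{-\sigma}$ of an integer, and $|b|\le Q^{\lambda/\sigma-1}<s_n$. By the best approximation property of convergents, the distance from $bz$ to $\Z$ is at least $1/(2s_n)=Q^{-\omega}/2$. This is impossible for large $n$.
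\end{proof}

\section{Nested construction}\label{sec:nested}

In this section $k=1$, so $\Omega$ is an interval. We bound the Hausdorff dimension from below by constructing a point outside any given small cover. Accordingly, fix $\theta\in[0,1)$ and a union of open intervals
\[
G=\bigcup_{m\ge1}G_m\qquad\text{with}\qquad\sum_m|G_m|^\theta<\infty.
\]
If $\theta=0$, we take $G=\emptyset$.

A \emph{state} $(U,\varphi)$ consists of a compact interval $U\subset\Omega$ and functions $\varphi_j:\N\to[0,\infty)$, one for each $f_j$, subject to the following conditions.
\begin{itemize}
\item Only finitely many $\varphi_j$ are not identically zero. We call their indices \emph{active}.
\item $\lambda(\varphi_j)>2$ for every $j$, where $-\log0=\infty$.
\item The compact set
\[
K(U,\varphi)=\{x\in U\setminus G:|f_j(x)-r/s|\ge\varphi_j(s)\text{ for all }j\text{ and all }(r,s)\in\Z\times\N\}
\]
has positive measure.
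\end{itemize}
We shall only shrink $U$ and increase the $\varphi_j$, so that $K(U,\varphi)$ decreases.

\begin{lem}\label{lem:easy}
Let $(U,\varphi)$ be a state.
\begin{enumerate}[\rm(i)]
\item If $Z$ is a relatively closed null subset of $\Omega$, then there is a state $(U',\varphi)$ with $U'\subset U\setminus Z$.
\item Let $j$ be an index and let $\chi:\N\to[0,\infty)$ satisfy $\lambda(\chi)>2$. If $s_0$ is large, then replacing $\varphi_j(s)$ by $\max\{\varphi_j(s),\chi(s)\}$ for all $s>s_0$ gives a state.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), take a small interval around a density point of $K(U,\varphi)$ lying outside $Z$. For (ii), use (i) to find a state $(U',\varphi)$ with $U'\subset U$ and $f_j'\ne0$ on $U'$. The new conditions remove from $U'$ a set of measure $O(\sum_{s>s_0}s\chi(s))$, which tends to zero as $s_0\to\infty$.
\end{proof}

The main step inserts one good approximation to $f_i(x)$ while keeping all the lower bounds.

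\begin{lem}\label{lem:step}
Let $(U,\varphi)$ be a state and let $i$ be an index. Let $0<c<1$, and let $\lambda>2$ satisfy $\theta\lambda<2$. For each active $j\ne i$, let $2<\sigma_j<\lambda(\varphi_j)$. Let $\rho:\N\to(0,\infty)$ satisfy $\rho(q)=o(q^{-2})$, and assume the following.
\begin{enumerate}[\rm(i)]
\item If $q$ is large and $s\ge q$, then $\varphi_i(s)\le c\rho(q)$.
\item For every $D$ there are arbitrarily large $Q$ such that $\rho(q)\ge Q^{-\lambda}$ for all integers $q\in[Q/2,Q]$, and $Q$ is not $(\lambda,\sigma_j,D)$-resonant for $g$ for any relation $f_j=g(f_i)$ with $j$ active.
\end{enumerate}
Then there are fractions $p/q$ with $q$ arbitrarily large, and corresponding states $(U',\varphi)$ with $U'\subset U$, such that
\[
0<f_i(x)-p/q<\rho(q)\qquad\text{for all }x\in U'.
\]
\end{lem}

\begin{proof}
In this proof $j$ ranges over $i$ and the active indices. By Lemma~\ref{lem:easy}(i), we may assume that no $f_j'$ vanishes on $U$. We take $f_i$ as a new coordinate near $U$. This changes lengths by bounded factors, so we may assume that $f_i(x)=x$. If some $f_j$ with $j\neq i$ is now a rational function, then by analytic continuation it is the function $g$ of a relation $f_j=g(f_i)$.

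Choose real numbers $2<\tau_j<\kappa_j<\lambda(\varphi_j)$, with $\tau_j>\sigma_j$ when $j\ne i$. Then $\varphi_j(s)\le s^{-\kappa_j}$ for large $s$. Put $C=1+\max_j\sup_U|f_j'|$. Let $D$ be at least as large as each of the degrees given by Lemma~\ref{lem:count} for $f_j$ on $U$, $j\ne i$, with the parameters $\lambda,\tau_j,\sigma_j,C$. Below, $Q$ tends to infinity through the values provided by (ii).

\smallskip
\emph{Candidates.} A \emph{candidate} is an interval
\[
U_{p,q}=\Bigl(\frac pq+c\rho(q),\ \frac pq+\rho(q)\Bigr),\qquad q\in[Q/2,Q]\text{ prime},\quad p\in qU\cap\Z,\quad q\nmid p.
\]
The fractions $p/q$ are $Q^{-2}$-separated and $\rho(q)\le Q^{-2}$, so the candidates are disjoint. Let $N\asymp Q^2/\log Q$ be the sum of the primes in $[Q/2,Q]$. The number of candidates meeting an interval $Y$ is at most
\begin{equation}\label{eq:meet}
\min\bigl\{N(|Y|+4/Q),\ Q^2|Y|+2\bigr\}.
\end{equation}
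If $|Y|\le1$, this is at most $5N|Y|^\theta+2$ for large $Q$. To see this, use the first bound when $|Y|\ge1/Q$ and the second otherwise.

Let $w=|K(U,\varphi)|>0$, and let $m_1$ be a large integer, to be chosen independently of $Q$. Let $K_1$ be the set of $x\in U$ which lie in no $G_m$ with $m\le m_1$, and which satisfy the inequalities defining $K(U,\varphi)$ for all $s\le m_1$. This is a finite union of intervals containing $K(U,\varphi)$. So it contains $(|K_1|+o(1))N\ge wN/2$ candidates. From these we discard four classes.

\begin{enumerate}
\item \emph{Candidates meeting some $G_m$ with $m>m_1$ and $|G_m|\ge Q^{-\lambda}$.} There are $O(Q^{\theta\lambda})$ such $G_m$. So the class has size $\ll N\sum_{m>m_1}|G_m|^\theta+Q^{\theta\lambda}$.

\item \emph{Candidates at least half covered by the $G_m$ with $|G_m|<Q^{-\lambda}$.} These $G_m$ have total length $O(Q^{-\lambda(1-\theta)})$, and each candidate has length at least $(1-c)Q^{-\lambda}$. So the class has size $O(Q^{\theta\lambda})$.

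\item \emph{Candidates containing a point $x$ with $|f_j(x)-r/s|<\varphi_j(s)$ for some $j$, $r$ and $m_1<s\le Q^{1/3}$.} For given $j$ and $s$, such points lie in $O(s)$ intervals of length $O(\varphi_j(s))$. By \eqref{eq:meet}, the class has size $\ll N\sum_j\sum_{s>m_1}s\varphi_j(s)+NQ^{-1/3}$.

\item \emph{Candidates for which \eqref{eq:badpair} has a solution with $g=f_j$ and $\tau=\tau_j$ for some $j$, where $r/s\ne p/q$ is required if $j=i$.} For $j\ne i$ there are $o(N)$ of these, by Lemma~\ref{lem:count}. For $j=i$ we have $1\le|ps-rq|\le Cqs^{1-\tau_i}$. This forces $s<q$ when $Q$ is large, so $s$ is invertible modulo $q$. For given $q$ and $s$ there are therefore $O(qs^{1-\tau_i})$ values of $p$. Summing over $s\ge Q^{1/3}$ and over $q$ gives $O(Q^{2-(\tau_i-2)/3})=o(N)$.
\end{enumerate}
The implied constants do not depend on $m_1$, and $\theta\lambda<2$. Choosing first $m_1$ and then $Q$ large, we find a candidate $U_{p,q}\subset K_1$ which belongs to none of the four classes.

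\smallskip
\emph{A surviving candidate meets $K(U,\varphi)$ in positive measure.} Write $\rho=\rho(q)$. Suppose that $x\in U_{p,q}$ satisfies $|f_j(x)-r/s|<\varphi_j(s)$. Then $s>Q^{1/3}$, by the definition of $K_1$ and by (3). If $j=i$, then $r/s\ne p/q$, since otherwise $s\ge q$ and (i) is contradicted. If we had $s^{-\tau_j}\ge\rho$, then $s\le Q^{\lambda/\tau_j}$ and
\[
|f_j(p/q)-r/s|\le s^{-\kappa_j}+(C-1)\rho\le Cs^{-\tau_j},
\]
which is excluded by (4). Hence $s>\rho^{-1/\tau_j}$.

Let $S=2^n\rho^{-1/\tau_j}$ with $n\ge0$. Distinct rationals $r/s$ with $S\le s<2S$ are $(2S)^{-2}$-separated. So only $O(\rho S^2+1)$ of them lie within $S^{-\kappa_j}$ of $f_j(U_{p,q})$. The set of all $x$ as above therefore has measure
\[
\ll\sum_j\sum_S(\rho S^2+1)S^{-\kappa_j}\ll\sum_j\bigl(\rho^{1+(\kappa_j-2)/\tau_j}+\rho^{\kappa_j/\tau_j}\bigr)=o(\rho).
\]
By the definition of $K_1$ and by (1) and (2), the set $G$ covers at most half of $U_{p,q}$. Thus $|K(U,\varphi)\cap U_{p,q}|>0$ for large $Q$, and a sufficiently large compact subinterval $U'$ of $U_{p,q}$ has the required properties.
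\end{proof}

From now on we treat two cases in parallel.
\begin{itemize}
\item \emph{Case I.} The hypotheses of Theorem~\ref{thm:exact} hold, $\cE$ is the set in that theorem, and $d_0=\inf_i2/\lambda_i$.
\item \emph{Case II.} Condition (c) of Theorem~\ref{thm:full} holds, $\cE$ is the set \eqref{eq:level}, and $d_0=\inf_i2/\mu_i$.
\end{itemize}

\begin{prop}\label{prop:curve}
Let $k=1$. In both cases $\cE$ is not contained in a countable union of closed null sets, and $\mathcal H^\theta(\cE)>0$ for every $0<\theta<d_0$.
\end{prop}

\begin{proof}
Fix a compact interval $U_0\subset\Omega$. Let $\theta=0$ or $0<\theta<d_0$, let $G$ be as above with $|G|<|U_0|$, and let $Z_1,Z_2,\dots$ be relatively closed null subsets of $\Omega$. It suffices to find a point of $\cE$ outside $G\cup\bigcup_nZ_n$. Indeed, if $\mathcal H^\theta(\cE)=0$, then $\cE$ is covered by such a set $G$. We include among the $Z_n$ all the sets $f_j^{-1}(r)$ with $r\in\Q$.

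Start from the state $(U_0,0)$, and carry out the following countably many tasks one after another, in any order.
\begin{enumerate}
\item For each $n$, make $U$ disjoint from $Z_n$, using Lemma~\ref{lem:easy}(i).
\item For each $j$ and $n$, apply Lemma~\ref{lem:easy}(ii) with $\chi=(1-1/n)\psi_j$ in Case~I, and with $\chi(s)=s^{-\mu_j-1/n}$ in Case~II. In Case~II omit the indices with $\mu_j=\infty$.
\item For each $i$ and $n$, apply Lemma~\ref{lem:step} with $q\ge n$ and with the parameters given below. In Case~II omit the indices with $\mu_i=2$.
\end{enumerate}

In Case~I, at any stage there is $c\in(0,1)$ with $\varphi_j\le c\psi_j$ for all $j$. Take this $c$ and $\rho=\psi_i$. Hypothesis (i) of Lemma~\ref{lem:step} follows from monotonicity. Choose $\lambda>\lambda_i$ and $\sigma_j\in(2,\lambda_j)$ so close to $\lambda_i$ and $\lambda_j$ that $\theta\lambda<2$, and that $\sigma_j\deg g>\lambda$ for each relation $f_j=g(f_i)$ with $j$ active and $g\in\Q(X)$. There are infinitely many integers $Q$ with $\psi_i(Q)\ge Q^{-\lambda}$. Hypothesis (ii) now follows from monotonicity and Lemma~\ref{lem:nonres}(i),(ii).

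In Case~II, fix for each $i$ with $\mu_i>2$ a sequence $\lambda_{i,n}\in(2,\mu_i)$ increasing to $\mu_i$. Take $\lambda=\lambda_{i,n}$, $\rho(q)=q^{-\lambda}$ and $c=1/2$. Then $\theta\lambda<2$. Hypothesis (i) holds because $\varphi_i=0$ or $\varphi_i(s)\le s^{-\mu_i}$. Every active $j$ has $\lambda(\varphi_j)>\mu_j$, so we may choose $\sigma_j\in(\mu_j,\lambda(\varphi_j))$. Hypothesis (ii) then follows from condition (c).

The sets $K(U,\varphi)$ obtained in this way are compact, non-empty and nested. Let $x$ be a common point. It lies outside $G$ and all the $Z_n$, so each $f_i(x)$ is irrational. In Case~I, the tasks (3) give $f_i(x)\in W(\psi_i)$, and the tasks (2) give $f_i(x)\notin W(c\psi_i)$ for every $c<1$. In Case~II they give $\mu(f_i(x))\ge\mu_i$ and $\mu(f_i(x))\le\mu_i$, these inequalities being automatic for the omitted indices. Hence $x\in\cE$.
\end{proof}

\section{From curves to manifolds}\label{sec:manifold}

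Restricting the family to a curve may create new relations. For instance, any two non-constant coordinate functions are related along a line. We therefore foliate part of $\Omega$ by curves on which this does not happen.

\begin{lem}\label{lem:foliate}
Let $k\ge2$. There is an analytic diffeomorphism $\Phi$ from $(-1,1)\times(-1,1)^{k-1}$ onto an open subset of $\Omega$ such that, for almost every $y$, the functions $t\mapsto f_i(\Phi(t,y))$ are non-constant and have exactly the same relations as the $f_i$.
\end{lem}

\begin{proof}
After an affine change of variables we may assume that $[-2,2]^k\subset\Omega$. Consider the following countably many finite lists of functions:
\begin{itemize}
\item the list $1,f_i$, for each $i$;
\item the list $f_i^n,\ f_i^nf_j$ $(0\le n\le d)$, for each $d$ and each $i\ne j$ with no relation $f_j=g(f_i)$.
\end{itemize}
Each list is linearly independent on $\Omega$. It suffices to keep all of them linearly independent on almost every curve.

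Let $\mathcal B$ be the open unit ball in the Banach space of series $\gamma(t)=\sum_{n\ge0}c_nt^n$, $c_n\in\R^{k-1}$, with norm $\sum_n|c_n|$. For a list $h_1,\dots,h_n$, consider the set of $\gamma\in\mathcal B$ such that
\begin{equation}\label{eq:indep}
\det\bigl(h_a(t_b,\gamma(t_b))\bigr)_{a,b}\ne0\qquad\text{for some }t_1,\dots,t_n\in(-1,1).
\end{equation}
This set is open, and we claim that it is dense. The function $\det(h_a(x_b))$ is analytic on $\Omega^n$ and is not identically zero, so it is non-zero on a dense set. Given $\gamma$ and distinct $t_1^0,\dots,t_n^0\in(-1,1)$, it is therefore non-zero at points $x_b=(t_b,z_b)$ arbitrarily close to $(t_b^0,\gamma(t_b^0))$. Add to $\gamma$ the Lagrange polynomial taking the values $z_b-\gamma(t_b)$ at $t_b$. This is an arbitrarily small perturbation, and it satisfies \eqref{eq:indep}.

By Baire's theorem, some $\gamma\in\mathcal B$ satisfies \eqref{eq:indep} for all lists. Put $\Phi(t,y)=(t,\gamma(t)+y)$. For each list, $\det(h_a(\Phi(t_b,y)))$ is an analytic function of $y$ which is non-zero at $y=0$. So it is non-zero for almost every $y$.
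\end{proof}

\begin{prop}\label{prop:dim}
For every $k\ge1$, in Cases I and II we have $\dimH\cE=k-1+d_0$ and $\dimP\cE=k$.
\end{prop}

\begin{proof}
\emph{Upper bound.} Fix $i$, and let $\alpha=\lambda_i$ in Case~I and $\alpha=\mu_i$ in Case~II. Then $f_i(\cE)$ lies in $Y=\{y:\mu(y)\ge\alpha\}$, which has Hausdorff dimension $2/\alpha$. Near a point where $\nabla f_i\ne0$, the set $f_i^{-1}(Y)$ is diffeomorphic to a subset of $Y\times\R^{k-1}$. The critical points of $f_i$ lie in the zero set of a non-zero analytic function, which has dimension at most $k-1$. Hence $\dimH\cE\le k-1+2/\alpha$.

\emph{Lower bound.} For $k=1$ this is Proposition~\ref{prop:curve}, so let $k\ge2$. The hypotheses of Cases I and II involve the $f_i$ only through their relations. By Lemma~\ref{lem:foliate}, Proposition~\ref{prop:curve} applies to the slice $\cE_y=\{t:\Phi(t,y)\in\cE\}$ for almost every $y\in(-1,1)^{k-1}$. These slices are non-empty, so projecting onto $y$ gives $\dimH\cE\ge k-1$. For $0<\theta<d_0$, the slicing inequality \cite[Theorem~7.7]{Mat} gives
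\[
\mathcal H^{k-1+\theta}(\Phi^{-1}(\cE))\gg\int^*\mathcal H^\theta(\cE_y)\,dy>0.
\]

\emph{Packing dimension.} A subset of $\R^k$ of packing dimension less than $k$ is covered by countably many bounded sets of upper box dimension less than $k$. Their closures are null sets. For $k=1$, such a cover of $\cE$ contradicts Proposition~\ref{prop:curve}. For $k\ge2$, Fubini's theorem turns such a cover of $\Phi^{-1}(\cE)$ into a cover of almost every $\cE_y$ by countably many closed null sets, which gives the same contradiction.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
This is Case~I of Proposition~\ref{prop:dim}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:full}]
Case~II of Proposition~\ref{prop:dim} shows that (c) implies (b), and clearly (b) implies (a). Assume (a). Let $x$ be a point of \eqref{eq:level}, fix data as in (c), and put $y=f_i(x)$. There are fractions $p/q$ with $q$ arbitrarily large and $|y-p/q|<q^{-\lambda}$. It suffices to show, for each relation $f_j=g(f_i)$ in the collection, that only finitely many of these $q$ are $(\lambda,\sigma_j,D)$-resonant for $g$.

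Suppose that $R=A/B$, of degree $e$, satisfies \eqref{eq:res} with $Q=q$ and $\sigma=\sigma_j$. Put $T=h(R)q^e\ge q$. The integers $a=q^eA(p/q)$ and $b=q^eB(p/q)$ are not both zero, and $|b|\ll T$. Since $y$ is not a pole of $g$, for large $q$ we have
\[
|bg(y)-a|\le|b|\,|g(y)-g(p/q)|+|bg(p/q)-a|\ll Tq^{-\lambda}+T\delta(g,R)\ll T^{1-\sigma_j}.
\]
In particular $b\ne0$ for large $q$. Now $g(y)=f_j(x)$ is irrational and has exponent $\mu_j$. Fixing $\nu\in(\mu_j,\sigma_j)$, we get $|bg(y)-a|\gg|b|^{1-\nu}\gg T^{1-\nu}$. So $T$ is bounded, and hence so is $q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
If the stated inequalities hold, then condition (c) of Theorem~\ref{thm:full} follows from Lemma~\ref{lem:nonres}(i),(ii). Indeed, for $g\in\Q(X)$ we have $\lambda<\mu_i\le\mu_j\deg g<\sigma_j\deg g$. Conversely, suppose that $\mu_j\deg g<\mu_i$ for some relation with $g\in\Q(X)$. Choose $\sigma_j>\mu_j$ and $\lambda<\mu_i$ with $\sigma_j\deg g<\lambda$. Taking $R=g$ shows that every large $Q$ is $(\lambda,\sigma_j,\deg g)$-resonant, so (c) fails.
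\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Roth}]
We may assume that $\varepsilon<1$. Suppose that the inequality fails for $(p,r,s)$, and let $S\le2q^L$ be the power of two with $S/2<s\le S$. For large $q$ we have $|sf(p/q)-r|\le\Delta$, where $\Delta=q^{-\varepsilon/2}/S$. Apply Proposition~\ref{prop:inverse} with the parameters $\varepsilon/2$ and $L+1$. Alternative (B) contradicts \eqref{eq:nonrat} for the pair $(A(qX),B(qX))$. So (A) holds for each of the $O(\log q)$ values of $S$, and the theorem follows after decreasing $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sum}]
(i) Let $z$ be irrational. Apply Theorem~\ref{thm:full} to $f_1(x)=x$ and $f_2(x)=z-x$, with $(\mu_1,\mu_2)=(\alpha,\beta)$. For each $i$ there is just one relation $f_j=g(f_i)$, and $g=z-X$. In condition (c) we have
\[
\lambda<\mu_i\le\mu_j(\mu_j+1)<\sigma_j(\sigma_j+1).
\]
So (c) holds by Lemma~\ref{lem:nonres}(iii), and $z\in M(\alpha)+M(\beta)$.

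(ii) Choose real numbers $\sigma>\beta$ and $\lambda<\alpha$ with $\lambda>\sigma(\sigma+1)$, and put $u=\sigma/(\lambda-\sigma)$. Then $\sigma u<1$, so there is $w>1$ with
\begin{equation}\label{eq:w}
\sigma(1+uw)<1+w.
\end{equation}
Let $t_n=\lceil3^{w^n}\rceil$, and let $Z$ be the set of $z\in(0,1)$ whose partial quotients satisfy $t_n\le a_n(z)<2t_n$ for all $n$. By \cite[Lemma~3.2]{FLWW}, which applies to any sequence of integers $t_n\ge3$ tending to infinity,
\[
\dimH Z=\liminf_{n\to\infty}\frac{\log(t_1\cdots t_n)}{2\log(t_1\cdots t_n)+\log t_{n+1}}=\frac1{w+1}.
\]
We show that $Z$ is disjoint from $M(\alpha)+M(\beta)$.

Let $z\in Z$ have convergents $r_n/s_n$, so that $\log s_{n+1}/\log s_n\to w$. Let $x\in M(\alpha)$. There are fractions $p/q$ with $q$ arbitrarily large and $|x-p/q|<q^{-\lambda}$. Choose $n$ with $s_n^u\le q<s_{n+1}^u$. The first inequality gives $(s_nq)^\sigma\le q^\lambda$. The second, together with \eqref{eq:w}, gives $(s_nq)^\sigma\le s_ns_{n+1}$ for large $q$. Therefore
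\[
\Bigl|z-x-\frac{r_nq-ps_n}{s_nq}\Bigr|\le\frac1{s_ns_{n+1}}+q^{-\lambda}\le2(s_nq)^{-\sigma}.
\]
So $z-x$ is rational or has exponent at least $\sigma$. In either case $z-x\notin M(\beta)$.
\end{proof}

\begin{proof}[Proof of the corollaries]
For Corollary~\ref{cor:Mahler}, apply Theorem~\ref{thm:full} to the functions $x$ and $f(x)$. If $f$ is transcendental, there is no relation. In general the only possible relation is $x=g(f(x))$. For it, condition (c) involves $\lambda<\beta\le\alpha<\sigma$, and then \eqref{eq:res} fails for every $Q>1$.

For Corollary~\ref{cor:powers} we may assume that $x>0$, and apply Theorem~\ref{thm:exp} to $f_n(x)=x^n$ on $(0,\infty)$. The relations are exactly $f_{dn}=f_n^d$ with $d\ge2$.

For Corollary~\ref{cor:sums} we use Theorems~\ref{thm:exact} and~\ref{thm:exp} on $(0,\infty)$. If $\mu(z)=2$, then $z-X$ and $z/X$ are of Roth type, and each is its own inverse. The families $(x,\,z-x)$ and $(x,\,z/x)$ therefore give the first two assertions. Finally, for any real $z$, the three functions $x$, $e^x$ and $z-x-e^x$ are pairwise algebraically independent over $\R$. They satisfy no relation, and their sum is $z$.
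\end{proof}

\end{document}
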